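# The Pappas–Rapoport conjecture for Shimura varieties of pre-abelian type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct canonical integral models, in the sense of Pappas and Rapoport, for every Shimura variety whose adjoint datum is of abelian type. The result holds at every prime, including $p=2$, and at every parahoric level. The main new ingredient is that the $p$-adic period domains of Weil restrictions of split classical groups have no nontrivial geometric finite étale covers.

## 1. Introduction

Let $(G,X)$ be a Shimura datum with reflex field $\mathbf E$. Let $E$ be the completion of $\mathbf E$ at a place $v\mid p$, and let $k=\overline{\mathbb F}_p$. Fix a parahoric model $\mathcal G$ of $G_{\mathbb Q_p}$ and put $K_p=\mathcal G(\mathbb Z_p)$. Let $G^c$ be the quotient of $G$ by the anti-cuspidal part of its centre, and let $\mathcal G^c$ be the corresponding parahoric.

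For $K=K_pK^p$ with $K^p$ sufficiently small, $\mathrm{Sh}_K=\mathrm{Sh}_K(G,X)_E$ carries a $\mathcal G^c(\mathbb Z_p)$-torsor $\mathbb P_K$. It also carries an associated $\mathcal G^c$-shtuka $P_{K,E}$, bounded by the Hodge cocharacter $\mu$. Following [PR1, Da, DY], a system $(\mathscr S_K)_{K^p}$ of normal flat $\mathcal O_E$-models is *canonical* if the following hold.

1. $(\varprojlim\mathscr S_K)(R)=(\varprojlim \mathrm{Sh}_K)(R[1/p])$ for every discrete valuation ring $R$ of mixed characteristic over $\mathcal O_E$.
2. The prime-to-$p$ Hecke maps extend to finite étale maps.
3. $P_{K,E}$ extends to a shtuka $P_K$ on $\mathscr S_K$.
4. For $x\in\mathscr S_K(k)$, let $b_x$ be the Frobenius of $x^*P_K$. The completion of $\mathscr S_K$ at $x$, with its shtuka, is isomorphic to the completion of the integral local Shimura variety $\mathcal M^{\rm int}_{\mathcal G^c,b_x,\mu}$ at its base point, with its universal shtuka.

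Canonical models are unique. Pappas and Rapoport conjecture that they always exist.

### Previous results

The conjecture is known for Hodge type [PR1, DHKZ1] and for tori [Da]. Daniels and Youcis [DY] proved it for abelian type, for $p>3$ in their first version and for $p>2$ in the final one. Mao and Wu [MW] proved it for abelian type for all $p$, and also at quasi-parahoric level.

A datum is of *pre-abelian type* if $(G^{\rm ad},X^{\rm ad})$ is of abelian type. This class is strictly larger. For instance, it contains the data of type $D_n^{\mathbb H}$, $n\ge5$, with simply connected derived group, which are not of abelian type [De, §2.3].

Beyond abelian type, the known results need a hyperspecial subgroup.

- Madapusi and Youcis [MY, Theorem C] treat pre-abelian type at hyperspecial level for $p>2$, after work of Vasiu [Va] for $p\geq5$.
- General data at hyperspecial level and large $p$ are treated in [BST, MY].
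- Takaya [Ta, Theorem 6.32] passes from a hyperspecial level to the parahoric levels inside it.

### New results

**Theorem A.** *Let $(G,X)$ be of pre-abelian type, let $p$ be any prime, and let $\mathcal G$ be any parahoric model of $G_{\mathbb Q_p}$. Then a canonical integral model exists. It is finite étale over the canonical model for $G^{\rm ad}\times G^{\rm ab}$.*

For data not of abelian type, this is new in the following cases:

- $p=2$, at every level;
- $p$ odd and $K_p$ contained in no hyperspecial subgroup. This includes all primes where $G$ is ramified or not quasi-split.

**Corollary.** *If moreover $K_p$ is hyperspecial, the model is smooth and has Milne's extension property, also when $p=2$.*

The proof rests on a local theorem.

**Theorem B.** *Let $(H,b,\mu)$ be a local Shimura datum. Suppose $H^{\rm ad}$ is a product of groups $\mathrm{Res}_{F/\mathbb Q_p}H_0$ with $H_0$ split of type $A$, $B$, $C$ or $D$. Then, over any complete algebraically closed field $C/\breve E$, the admissible locus $\mathcal F^a_C$ in the flag variety is connected and all its finite étale covers are trivial.*

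Connectedness is known for all groups [GL2]. The assertion about covers is the new part. It allows degrees divisible by $p$. Some hypothesis on $H$ is needed, as Drinfeld's half-plane shows.

To prove Theorem A, we normalize the model for $G^{\rm ad}\times G^{\rm ab}$ in $\mathrm{Sh}_K$. Both the ramification of this normalization and the obstruction to extending the shtuka are measured by finite étale covers of the tubes of closed points (§§4–5). Theorem B shows that these covers split geometrically (§5). Special points show that they split over $\breve E$ (§6). We make no claim for data that are not of pre-abelian type.

## 2. Conventions and quoted results

All shtukas are bounded by the relevant image of $\mu$, with the sign conventions of [PR1]. A shtuka on an $\mathcal O_E$-scheme $V$ consists of shtukas on its $p$-adic completion and on $V_E$, identified on the overlap.

A *cover* is a finite étale cover. It is *split* if it is a disjoint union of copies of the base. The *tube* of a $k$-point of a model is the rigid generic fibre of its formal neighbourhood, taken after base change to $\mathcal O_{\breve E}$. We write $\mathrm{Sh}(G)$ for the limit over all levels.

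The infinite-level local Shimura variety $M_\infty(H,b)$ is an $H(\mathbb Q_p)$-torsor over $\mathcal F^a$. It classifies a point of the Hodge–Tate flag variety, together with an isomorphism between the corresponding modification of the trivial bundle and $\mathcal E_b$ on the Fargues–Fontaine curve [SW].

A *product of points* is an affinoid perfectoid $\mathrm{Spa}(R,R^+)$ with $R^+=\prod C_i^+$ and each $C_i$ algebraically closed. These form a basis for the v-topology. Every surjective étale map to $\mathrm{Spec}\,R^+$, or to $\mathrm{Spec}\,R^+/R^{\circ\circ}$, has a section.

We use the following results.

**(Q1) Abelian type** [MW, Theorem D]. Canonical models exist for abelian type, for all $p$ and all parahorics. For tori they are finite étale over $\mathcal O_E$ [Da].

These models have proper toroidal compactifications, étale locally given by normal torus embeddings [Wu, MW]. Consequently each connected component of $\mathscr S_{K,\mathcal O_{\breve E}}$ has connected special fibre. Indeed, this holds for the compactification by properness, and removing a toric boundary does not disconnect the special fibre étale locally (compare [LS]).

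**(Q2) Generic fibres** [PR1, §§2.5, 2.7]. In characteristic zero, an $\mathcal H$-shtuka is equivalent to an $\mathcal H(\mathbb Z_p)$-torsor with an equivariant Hodge–Tate map to the flag variety. On a normal flat separated $\mathcal O_E$-scheme of finite type, restriction of shtukas to the generic fibre is fully faithful. The same holds over $\mathcal O_{\breve E}$. Boundedness can be checked on the generic fibre [Da, Lemma 2.1].

**(Q3) Local models** [AGLR]. The local model $\mathbb M_{\mathcal H}\subset\mathrm{Gr}_{\mathcal H}$, which defines boundedness, is stable under $L^+\mathcal H$. Its special fibre is the admissible locus in the Witt vector affine flag variety. A homomorphism inducing an isomorphism of adjoint groups induces an isomorphism of local models for corresponding parahorics.

For a product of points, every map $\mathrm{Spd}\,R^+\to\mathrm{Gr}_{\mathcal H}$ is represented by an element of $\mathcal H(W(R^+)[1/\xi])$, where $\xi$ defines the leg. This is Anschütz's extension theorem [An] together with the formal separatedness of $\mathrm{Gr}_{\mathcal H}$; see [AGLR, §4].

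**(Q4) Tubes.** A homomorphism as in (Q3) induces isomorphisms between the completions of integral local Shimura varieties at corresponding $k$-points [PR2, Proposition 5.3.1]. The generic fibres of these completions are geometrically connected [Gl, GL1].

**(Q5) Algebraization** [Gü]. Let $R$ be an integral perfectoid ring with its $p$-adic topology; perfect rings are allowed. Then $\mathcal H$-shtukas over $\mathrm{Spd}\,R$ are equivalent to $\mathcal H$-torsors $P$ on $W(R^\flat)$ with an isomorphism $\varphi^*P[1/\xi]\cong P[1/\xi]$. The same holds for vector bundles. No bound is imposed in this statement.

**(Q6) Uniformization in Hodge type** ([PR1, §4.10], [GLX]; see [DHKZ2] for the infinite-level form). Let $(G_2,X_2)$ be of Hodge type. Let $y$ be a point of $\mathrm{Sh}(G_2)$ over an algebraic closure of $\breve E_2$ whose abelian variety has good reduction. Then for some $b$ there is a $G_2(\mathbb Q_p)$-equivariant map $M_\infty(G_2,b)\to\mathrm{Sh}(G_2)$ over $\breve E_2$ whose image contains $y$. It commutes with the Hodge–Tate maps and is étale at finite levels.

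**(Q7) Normalization** [dJ, §§7.3–7.4]. Let $V$ be a normal flat formal scheme of finite type over $\mathcal O_L$, with $L/\breve E$ finite. Let $\mathcal Y$ be its normalization in a cover $Y\to V_\eta$. The points of $\mathcal Y$ above a closed point $x$ correspond to the connected components of $Y$ over the tube of $x$. Their complete local rings are the rings of functions bounded by $1$ on these components. In particular, $\mathcal Y\to V$ is étale at the point attached to a component of degree one.

## 3. Proof of Theorem B

In this section, spaces are separated smooth Berkovich spaces of pure dimension over $C$. Geometric fibres are taken over complete algebraically closed fields. A space is *simply connected* if it is nonempty and connected and all its covers split. The affine line is simply connected, by the $p$-adic Riemann existence theorem [Lü].

We combine the cohomological dimension method of [GL2] with chains of subvarieties, as in the theory of rationally connected varieties.

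### 3.1. Thick open sets

Fix a prime $\ell\ne p$. Call a closed subset $Z$ of a $d$-dimensional space $Y$ *thin* if $H^i_c(Y,\mathcal A)=0$ for all $i>2d-2$ and all $\mathbb F_\ell$-sheaves $\mathcal A$ supported on $Z$. The complement of a thin set is *thick*. We use the base change, cohomological dimension and trace theorems of [Be].

Dense Zariski opens are thick. Thickness is preserved by enlarging the open set and by restricting to an open subspace. By excision, a thick open of a thick open is thick.

**Lemma 3.1.**

(a) *If $W\subset Y$ is thick and $Y'\to Y$ is a cover, then $\pi_0(Y'|_W)\to\pi_0(Y')$ is bijective. In particular, a cover that splits over $W$ is split.*

(b) *Let $g:Y\to B$ be smooth and $W\subset Y$ open. If $W$ is thick in every geometric fibre over a thick open $B_0\subset B$, then $W$ is thick.*

*Proof.* (a) By excision, $H^{2d}_c(Y'|_W,\mathbb F_\ell)\to H^{2d}_c(Y',\mathbb F_\ell)$ is bijective. These groups have bases indexed by connected components.

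(b) Let $e$ be the relative dimension, and let $\mathcal A$ be supported off $W$. The sheaf $R^jg_!\mathcal A$ vanishes for $j>2e$ and is supported off $B_0$ for $j>2e-2$. Apply the Leray spectral sequence. ∎

**Lemma 3.2.** *Let $T\to B$ be smooth, with simply connected geometric fibres and a section $s$. If $Y\to T$ is a cover and $s^*Y$ is split, then $Y$ is split.*

*Proof.* Let $s_1,\dots,s_n:B\to Y$ be the sections splitting $s^*Y$. Let $Y_i$ be the union of those components of fibres of $Y\to B$ that meet $s_i$. The $Y_i$ partition $Y$, and each maps bijectively to $T$ on geometric points. It suffices to show that they are open.

Let $g$ be any smooth map of relative dimension $e$. A section of $g$ has a cycle class, which is a section of $R^{2e}g_!\mathbb F_\ell(e)$. Its stalk is the basis vector indexed by the component of the fibre through the section. Two sections of a sheaf agree on an open set. So two sections of $g$ lie in the same fibre component over an open subset of the base.

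Apply this to $Y\times_BY\to Y$, the diagonal and $s_i$. The resulting open set is $Y_i$. ∎

**Lemma 3.3.** *Let $m\ge1$ and let $\Pi\subset\mathbb P^m$ be a hyperplane. Let $Z\subset\mathbb P^m$ be a closed set which is a union of $C$-linear subspaces of codimension at least two. Then every open $W\supset\mathbb P^m\setminus(\Pi\cup Z)$ is thick and simply connected.*

*Proof.* We first show that any closed union $Z_0$ of proper $C$-linear subspaces of a projective space is thin. It misses the Gauss point, so its complement contains a $C$-point $o$. Project from $o$. Then $Z_0$ meets each geometric fibre in a compact set of rational points. Such a set is profinite with algebraically closed residue fields, so it has cohomological dimension zero. Lemma 3.1(b) applies.

Hence $W$ is thick and connected. Choose a $C$-point $o\notin\Pi\cup Z$. Projection from $o$ maps the compact set $Z$ onto a closed union $Z'$ of proper linear subspaces of $\mathbb P^{m-1}$. So $Z'$ is thin.

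The blow-up of $\mathbb P^m\setminus\Pi$ at $o$ is an $\mathbb A^1$-bundle over $\mathbb P^{m-1}$. Its restriction to the complement of $Z'$ maps to $W$, and its zero section maps to $o$. By Lemma 3.2, every cover of $W$ splits on this restriction. Removing the zero section leaves a thick open subset of $W$. Apply Lemma 3.1(a). ∎

### 3.2. Chains

Let $\mathcal F$ be a flag variety and $W\subset\mathcal F$ a nonempty analytic open set. A *family* is an equivariant diagram
$$\mathcal F\xleftarrow{\ e\ }R\longrightarrow B$$
of projective homogeneous varieties. Its *members* are the geometric fibres of $R\to B$. Call the family *good* if $e^{-1}(W)$ meets each member in a set which is either empty, or thick and simply connected.

**Proposition 3.4.** *Suppose any two points of $\mathcal F$ are joined by a chain of bounded length of members of finitely many good families. Then $W$ is simply connected.*

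*Proof.* Fix $y_0\in W(C)$ and a cover $Y\to W$. Given a sequence of good families $R_i\to B_i$, put
$$T_0=\{y_0\},\qquad T_{i}=T_{i-1}\times_{\mathcal F}R_i\times_{B_i}R_i .$$
These are smooth connected projective varieties of chains, with endpoint maps $\mathrm{ev}_i:T_i\to\mathcal F$. Choose the sequence so that some $\mathrm{ev}_n$ is surjective.

Let $T_i^\circ\subset T_i$ be the locus where all vertices of the chain lie in $W$. The map
$$T_i^\circ\to T_{i-1}^\circ\times_{\mathcal F}R_i$$
has the diagonal as a section. Its geometric fibres are therefore nonempty, hence thick and simply connected. By induction, using Lemmas 3.1(b) and 3.2, $T_i^\circ$ is thick in $T_i$ and $\mathrm{ev}_i^*Y$ splits on it. So $\mathrm{ev}_n^{-1}(W)$ is connected and $Y$ splits over it. In particular $W$ is connected.

A Borel subgroup fixing $y_0$ acts on $T_n$, compatibly with $\mathrm{ev}_n$. It has a unipotent subgroup acting simply transitively on its open orbit $O\subset\mathcal F$. Hence $\mathrm{ev}_n$ has a section over $O$. Thus $Y$ splits over $O\cap W$, which is thick in $W$. ∎

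### 3.3. Modifications of bundles

Let $F/\mathbb Q_p$ be finite. We work on the Fargues–Fontaine curve for $F$, at a point $\infty$ with residue field $C$ and local parameter $\xi$.

**Lemma 3.5.** *Suppose $\mathcal E^+\supset\mathcal O^N$ has colength one at $\infty$. Then $\mathcal E^+\cong\mathcal O(1/r)\oplus\mathcal O^{N-r}$ for some $r$. A subsheaf of colength one in $\mathcal E^+$ is semistable if and only if it does not contain $\mathcal O(1/r)$.*

*Proof.* The slopes of $\mathcal E^+$ are nonnegative and its degree is one. This gives the decomposition. A degree-zero bundle containing $\mathcal O(1/r)$ is not semistable.

Any other subsheaf of colength one is an extension of $\mathcal O^{N-r}$ by a colength-one subsheaf of $\mathcal O(1/r)$. The latter is semistable of slope zero, because subsheaves of $\mathcal O(1/r)$ of smaller rank have degree at most zero. ∎

For an orthogonal bundle $\mathcal E$, let $Q(\mathcal E)$ be the quadric of isotropic lines in $\mathcal E|_\infty$. For $m\in Q(\mathcal E)$, lift a generator to an isotropic vector $\tilde m$ of the completed stalk. The Kneser *neighbour* $\mathcal E_m$ is generated by $\xi^{-1}\tilde m$ and the sections $s$ with $s(\infty)\perp m$. The neighbours are exactly the self-dual modifications at $\infty$ meeting $\mathcal E$ in colength one.

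**Lemma 3.6.** *Let $V$ be a quadratic space over $F$, and let $\mathcal E'=(V\otimes\mathcal O)_m$.*

(a) *$\mathcal E'$ fails to be semistable if and only if $m\subset I_C$ for some totally isotropic $F$-subspace $I\subset V$.*

(b) *In that case there is a nonzero totally isotropic $J\subset\mathcal E'|_\infty$ such that $\mathcal E'_{m'}$ is semistable if and only if $m'\not\perp J$.*

*Proof.* (a) Let $I$ be the smallest $F$-subspace with $m\subset I_C$. Let $\mathcal I$ be the saturation of $I\otimes\mathcal O$ in $V\otimes\mathcal O+\mathcal E'$. It has degree one, and by minimality of $I$ it has no quotient $\mathcal O$. So it is the summand $\mathcal O(1/r)$ of Lemma 3.5.

If $\mathcal I\subset\mathcal E'$, the form $\mathcal I\otimes\mathcal I\to\mathcal O$ vanishes for slope reasons, so $I$ is totally isotropic. Conversely, if $I$ is totally isotropic, choose $\tilde m$ in the completed stalk of $I\otimes\mathcal O$. Then $\mathcal I\subset\mathcal E'$.

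(b) The bundle $\mathcal I^\perp/\mathcal I=(I^\perp/I)\otimes\mathcal O$ is semistable of slope zero. Put $J=\mathcal I|_\infty$. If $m'\perp J$, then $\mathcal E'_{m'}$ contains $\mathcal I$ and is not semistable.

Otherwise choose a local section $w$ of $\mathcal I$ with $\langle w,\tilde m'\rangle=1$. On completed stalks,
$$\mathcal E'=\langle w,\tilde m'\rangle\perp L,\qquad \mathcal E'_{m'}=\langle\xi w,\xi^{-1}\tilde m'\rangle\perp L,\qquad \mathcal I=\langle w\rangle\oplus(\mathcal I\cap L).$$
So $\mathcal E'_{m'}$ has a filtration with graded pieces $\mathcal I_0$, $\mathcal I^\perp/\mathcal I$ and $\mathcal I_0^\vee$, where $\mathcal I_0\subset\mathcal I$ has colength one. All three are semistable of slope zero. ∎

### 3.4. Construction of good families

The bundles parametrized by $\mathcal F$ all have trivial Kottwitz invariant. So $W=\mathcal F^a_C$ is the semistable locus [Fa]. It is open and nonempty [SW], and we may assume that $H$ is adjoint.

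Write $\mathcal F_C=\prod\mathcal F_i$. The index $i$ runs over pairs consisting of a factor $\mathrm{Res}_{F/\mathbb Q_p}H_0$ and an embedding $F\to C$. Varying only the $i$-th coordinate modifies an $H_0$-bundle at one point $\infty$ of the curve for $F$.

For each nontrivial $\mathcal F_i$ we give a family whose members have all other coordinates fixed. In each case, chains of bounded length connect $\mathcal F_i$. By Proposition 3.4, it suffices to show that these families are good.

Consider a member meeting $W$. Rename its ground field $C$, and choose a $C$-point of $W$ on it. The $H_0$-bundle at this point is trivial, so we can represent it by $\mathcal E=V\otimes\mathcal O$, with $V$ the split standard space. The other points of the member are represented by modifications of $\mathcal E$.

**Grassmannians and Lagrangian Grassmannians (types $A$ and $C$).** Take the family of lines. The bundles on a line have colength one in a fixed $\mathcal E^+\supset\mathcal E$. By Lemma 3.5, the non-semistable ones form a proper linear subspace of the line. So $W$ meets the line in $\mathbb A^1$ or $\mathbb P^1$.

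**Quadrics (types $B$ and $D$).** Let $N=\dim V\ge5$. Take the whole quadric as the member. It is $Q(\mathcal E')$ for a neighbour $\mathcal E'$ of $\mathcal E$.

If $\mathcal E'$ is not semistable, Lemma 3.6(b) shows that $W$ contains the complement of a tangent hyperplane section. This complement is $\mathbb A^{N-2}$, and Lemmas 3.3 and 3.1(a) apply.

If $\mathcal E'$ is semistable, write $\mathcal E'=V'\otimes\mathcal O$. By Lemma 3.6(a), the complement $Z$ of $W$ is a closed union of linear spaces of dimension at most $\lfloor N/2\rfloor-1\le N-4$. Project from a point $o\notin Z$ of the quadric. This identifies the complement of the tangent section at $o$ with the complement of a hyperplane in $\mathbb P^{N-2}$. It maps $Z$ onto a closed union of linear subspaces of codimension at least two. Again Lemmas 3.3 and 3.1(a) apply.

**Spinor varieties (type $D_n$).** Here $\mathcal F_i$ is one family of Lagrangians in a quadratic space of dimension $2n$. For each Lagrangian $\Lambda'$ of the other family, take the $\mathbb P^{n-1}$ of Lagrangians meeting $\Lambda'$ in a hyperplane. The Lagrangian $\Lambda'$ defines a neighbour $\mathcal E'$ of $\mathcal E$. The member is a maximal linear subspace $\mathbb P^{n-1}\subset Q(\mathcal E')$.

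If $\mathcal E'$ is not semistable, the complement of $W$ in the member is a proper linear subspace, by Lemma 3.6(b).

Otherwise $\mathcal E'=V'\otimes\mathcal O$. Passing to a neighbour changes the Kottwitz invariant in $\pi_1(\mathrm{SO}(V))=\mathbb Z/2$. So $V'$ corresponds to the nontrivial class in $H^1(F,\mathrm{SO}(V))$ and has Witt index $n-2$. By Lemma 3.6(a), the complement of $W$ in the member is a closed union of linear subspaces of dimension at most $n-3$.

In both cases Lemma 3.3 applies. This exhausts the minuscule flag varieties of classical groups and proves Theorem B. ∎

## 4. Lifting shtukas along an isogeny

Let $f:H\to H'$ be a central isogeny of reductive groups over $\mathbb Q_p$. Let $\mathcal H$ and $\mathcal H'$ be the parahorics attached to one point $\mathbf x$ of the reduced building. A *lift* of an $\mathcal H'$-shtuka $P'$ is an $\mathcal H$-shtuka $P$ with an isomorphism $f_*P\cong P'$. The map $\mathcal H\to\mathcal H'$ need not be smooth, so we first factor it.

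Call a maximal torus *adapted* if it is the centralizer of a maximal $\breve{\mathbb Q}_p$-split torus, defined over $\mathbb Q_p$, whose apartment contains $\mathbf x$. Such tori exist [KP]. Fix an adapted torus $T\subset H$, and put $T'=f(T)$. Their connected Néron models $\mathcal T,\mathcal T'$ are closed subgroups of $\mathcal H,\mathcal H'$. The conjugation action of $T'$ on $H$ extends to the integral models by [KP, Corollary 2.10.10]. Put
$$\mathcal H^\dagger=\mathcal H\rtimes\mathcal T'.$$

**Lemma 4.1.** *The group $\mathcal H^\dagger$ is the parahoric of $H\rtimes T'$ at $\mathbf x$. The map $(h,t)\mapsto f(h)t$ gives a central extension*
$$1\to\mathcal T\to\mathcal H^\dagger\to\mathcal H'\to1 .$$

*Proof.* The group $\mathcal H^\dagger$ is smooth and affine with connected fibres, and $\pi_1(H\rtimes T')=\pi_1(H)\oplus X_*(T')$. So $(h,t)$ has trivial Kottwitz invariant if and only if $h$ does and $t\in\mathcal T'(\breve{\mathbb Z}_p)$. Such a $t$ fixes $\mathbf x$. The first assertion follows.

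The big cells of $\mathcal H$ and $\mathcal H'$ have the same root groups. Hence $\mathcal H^\dagger\to\mathcal H'$ is surjective on Lie algebras, so it is smooth and surjective. Its kernel is flat. It contains the closed central subgroup $\{(t,f(t)^{-1})\}\cong\mathcal T$ and has the same generic fibre, so the two are equal. ∎

For a lift $P$, let $P^\dagger$ be its pushout to $\mathcal H^\dagger$. Then $P$ is the fibre over $1$ of $P^\dagger\to P^\dagger/\mathcal H=\mathcal T'$. For a section $t$ of $\underline{\mathcal T'(\mathbb Z_p)}$, define the *twist* $tP$ to be the fibre over $t$. It is again a lift. It is bounded by (Q3), because $\mathrm{Gr}_{\mathcal H}\to\mathrm{Gr}_{\mathcal H^\dagger}$ is injective.

**Lemma 4.2.** *Let $P$ and $Q$ be lifts of $P'$ over a v-sheaf. The sheaf $\mathrm{Isom}(P,Q)$ of isomorphisms of lifts is finite étale. If all $\mathcal T(\mathbb Z_p)$-torsors on the base are trivial, then $P\cong tQ$ for some $t$. The isomorphism class of $tQ$ depends only on $t$ modulo $f(\mathcal T(\mathbb Z_p))$.*

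*Proof.* The isomorphisms of underlying torsors $P^\dagger\to Q^\dagger$ over $P'$ form a $\mathcal T$-torsor, with a Frobenius that is meromorphic along the leg.

This Frobenius has no pole. To see this, locally identify $P^\dagger$ with $Q^\dagger$ along the leg, and trivialize them. Their Frobenius modifications then define two points of $\mathbb M_{\mathcal H^\dagger}$ with the same image in $\mathbb M_{\mathcal H'}$. These points are equal by (Q3).

By [SW, Proposition 22.6.1], the isomorphisms of shtukas $P^\dagger\to Q^\dagger$ over $P'$ therefore form a $\mathcal T(\mathbb Z_p)$-torsor $D$. Each of them carries $P$ onto $tQ$ for a unique $t$. This defines a map $D\to\underline{\mathcal T'(\mathbb Z_p)}$, equivariant for $\tau\mapsto f(\tau)^{-1}$, whose fibre over $1$ is $\mathrm{Isom}(P,Q)$. All assertions follow, since $\mathcal T(\mathbb Z_p)\to\mathcal T'(\mathbb Z_p)$ has finite kernel and open image. ∎

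**Lemma 4.3.**

(a) *Let $\mathrm{Spa}(R,R^+)$ be affinoid perfectoid of characteristic $p$, and put $\bar R=R^+/R^{\circ\circ}$. The categories of covers of $\mathrm{Spd}\,R^+$, $\mathrm{Spd}\,\bar R$ and $\mathrm{Spec}\,\bar R$ are naturally equivalent.*

(b) *Let $A$ be a complete noetherian local $\mathcal O_{\breve E}$-algebra with residue field $k$. Then $\mathrm{Spd}\,A$ is connected and all its covers split.*

*Proof.* (a) Let $\varpi$ be a pseudo-uniformizer. Then $\mathrm{Spd}\,R^+$ is the v-sheaf of the $p$-adic perfectoid ring $W(R^+)/(p-[\varpi])$.

A $\mathbb Z_p$-local system is the same as a vector shtuka whose Frobenius is an isomorphism. By (Q5), such local systems on $\mathrm{Spd}\,R^+$ are étale $\varphi$-modules over $W(R^+)$, that is, local systems on $\mathrm{Spec}\,R^+$. The same holds for $\bar R$. Now pass to étale algebra objects, and use that $(R^+,R^{\circ\circ})$ is a henselian pair.

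(b) A map $\mathrm{Spa}(R,R^+)\to\mathrm{Spd}\,A$ extends canonically to $\mathrm{Spd}\,R^+$. On $\mathrm{Spd}\,\bar R$ the extension factors through $\mathrm{Spd}\,k$. By (a), each section of a cover over $\mathrm{Spd}\,k$ therefore extends uniquely to $\mathrm{Spd}\,A$. Covers of $\mathrm{Spd}\,k$ split, again by (Q5). ∎

**Proposition 4.4.** *Let $V$ be a $p$-adic formal scheme of finite type over $\mathcal O_E$. Every $\mathcal H'$-shtuka $P'$ on $V$ has a lift étale locally on $V$.*

*Proof.* **Step 1: a computation.** Let $W$ be the Witt ring of a perfect ring. Suppose a shtuka is given by $g'=f(g)h'$, with $g\in\mathcal H(W[1/\xi])$ bounded and $h'\in\mathcal H'(W)$. We claim that it lifts after an étale covering of the perfect ring.

By Lemma 4.1, étale locally $h'=f(h)t'$ with $t'\in\mathcal T'(W)$. Absorb $h$ into $g$.

For some $n$, the $n$-th power map of $\mathcal T'$ factors through $f$. By the logarithm, $f(\mathcal T(W))$ therefore contains $\ker(\mathcal T'(W)\to\mathcal T'(W/p^m))$ for some $m$ independent of $W$. Apply Lang's theorem to the Greenberg transform of $\mathcal T'$ modulo $p^m$. After a finite étale extension, we find $s\in\mathcal T'(W)$ and $t\in\mathcal T(W)$ with $t'\varphi(s)=f(t)s$. Then
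$$s^{-1}g'\varphi(s)=f\big(s^{-1}(gt)s\big).$$
The element $s^{-1}(gt)s\in\mathcal H(W[1/\xi])$ is bounded, by (Q3) for $\mathcal H^\dagger$. It defines a lift.

**Step 2: the special fibre.** By (Q5) and (Q3), the restriction of $P'$ to the perfect special fibre has the form of Step 1 étale locally. So we may assume that $V$ is affine and that this restriction has a lift $\bar P$.

**Step 3: extension.** A map to $V$ from a product of points $S=\mathrm{Spa}(R,R^+)$ extends canonically to $\mathrm{Spd}\,R^+$. There $P'$ is given by some $g'\in\mathcal H'(W(R^+)[1/\xi])$, by (Q5).

By (Q3), the corresponding point of $\mathbb M_{\mathcal H'}=\mathbb M_{\mathcal H}$ is represented by some $g\in\mathcal H(W(R^+)[1/\xi])$. The element $f(g)^{-1}g'$ has no pole along $\xi$ over $S$. Since $W(R^+)/\xi$ injects into $R^\sharp$, this element lies in $\mathcal H'(W(R^+))$. Step 1 now gives a lift $Q$ over $\mathrm{Spd}\,R^+$.

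By Lemmas 4.2 and 4.3(a), over $\mathrm{Spd}\,\bar R$ we have $\bar P\cong tQ$ for some $t$, and $t$ extends to $\mathrm{Spd}\,R^+$. So there is a lift over $\mathrm{Spd}\,R^+$ together with an identification with $\bar P$ over $\mathrm{Spd}\,\bar R$. By the same lemmas, this pair is unique up to unique isomorphism. Its restriction to $S$ is therefore functorial in $S$, and v-descent gives a lift on $V$. ∎

## 5. Covers of tubes split geometrically

Now let $(G,X)$ be of pre-abelian type. Consider the isogeny
$$f:G\to G'=G^{\rm ad}\times G^{\rm ab}.$$
The induced datum $(G',X')$ is of abelian type and has the same reflex field. Let $K'_p$ be the parahoric corresponding to $K_p$. Choose a small subgroup $K'^p\supset f(K^p)$ of product form. Let $\mathscr S'$ be the canonical model at level $K'=K'_pK'^p$, with shtuka $P'$.

We apply §4 to the isogeny $H=G^c_{\mathbb Q_p}\to H'=G'^c_{\mathbb Q_p}$, so that $\mathcal H=\mathcal G^c$. The map $\mathrm{Sh}_K\to\mathscr S'_E$ is finite étale, and $P_{K,E}$ is a lift of the pullback of $P'$.

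Let $C$ be a completed algebraic closure of $\breve E$. Fix an embedding $\iota_0:\overline{\mathbb Q}\to C$ inducing $v$, and extend it to an isomorphism $\mathbb C\cong C$.

Fix $x\in\mathscr S'(k)$. Let $A$ be the complete local ring of $\mathscr S'_{\mathcal O_{\breve E}}$ at $x$, and let $U$ be its tube. It is smooth, and it is geometrically connected by (Q4). Lifts of $P'$ over $\mathrm{Spd}\,A$ exist by Proposition 4.4.

**Lemma 5.1.** *Let $P$ be a lift of $P'$ over $\mathrm{Spd}\,A$, with Frobenius $b$ at the closed point. Then $(\mathrm{Spd}\,A,P)$ is isomorphic to the completion of $\mathcal M^{\rm int}_{\mathcal H,b,\mu}$ at its base point, with its universal shtuka.*

*Proof.* By axiom 4 for $\mathscr S'$ and (Q4), we can identify this completion with $\mathrm{Spd}\,A$ so that the universal shtuka $Q$ is a lift of $P'$. By Lemmas 4.2 and 4.3(b), $P\cong tQ$ with $t\in\mathcal T'(\mathbb Z_p)$.

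As a shtuka, $tQ$ is the pushout of $Q$ along conjugation by $t^{-1}$. So it is the universal shtuka for $t^{-1}bt$. Finally, the pointed space $\mathcal M^{\rm int}$ depends only on the isomorphism class of the shtuka at its base point. ∎

For a lift $P$ over $\mathrm{Spd}\,A$, define a cover $Y_P\to U$ as follows. Its fibre over $u$ consists of the pairs $(y,\alpha)$, where $y\in\mathrm{Sh}_K$ lies over $u$ and $\alpha:y^*P_{K,E}\to u^*P$ is an isomorphism of lifts. It is finite étale by Lemma 4.2. By (Q2), $\alpha$ is the same as an isomorphism of $\mathcal H(\mathbb Z_p)$-torsors lifting the given isomorphism of $\mathcal H'(\mathbb Z_p)$-torsors.

We will show that $Y_P$ splits over $C$. We need the following consequence of (Q6).

**Lemma 5.2.** *Let $(G_1,X_1)$ be an adjoint datum of abelian type whose reflex field lies in $\mathbf E$. Let $\mathbb P_1\to U$ be a torsor under a compact open subgroup $K_{1,p}\subset G_1(\mathbb Q_p)$. Let*
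$$\theta:\mathbb P_1\to\mathrm{Sh}(G_1),\qquad j:\mathbb P_1\to M_\infty(G_1,b_1)$$
*be equivariant maps over $\breve E$ inducing the same Hodge–Tate map. Then there is a $G_1(\mathbb Q_p)$-equivariant map $\Theta:M_\infty(G_1,b_1)_C\to\mathrm{Sh}(G_1)_C$ with $\Theta\circ j=\theta$ over $C$.*

*Proof.* Choose a classical point $u\in U$, and a geometric point $z$ in the image under $\theta$ of the fibre above $u$. The map $\theta$ induces a map from $U$ to the Shimura variety of level $K_{1,p}$ at $p$ and infinite level away from $p$. So the $\ell$-adic Galois representation at $u$ is trivial.

A Hecke translate of $z$ lifts to a Shimura variety of Hodge type $\mathrm{Sh}(G_2)$ with $G_2^{\rm ad}=G_1$. The unipotent $\ell$-adic monodromy at the lifted point is central in $G_2$, hence trivial. So its abelian variety has potentially good reduction.

Apply (Q6), induce from $G_2(\mathbb Q_p)$ to $G_1(\mathbb Q_p)$, and undo the Hecke translation. Over a finite extension $L/\breve E$, we obtain an equivariant map $\Theta:M_\infty(G_1,b)\to\mathrm{Sh}(G_1)$ whose image contains $z$. It is étale at finite levels and commutes with the Hodge–Tate maps.

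Enlarge $L$. By étaleness, on a small connected neighbourhood $U_0\subset U_L$ of $u$, the map to a finite-level Shimura variety lifts to $M_\infty(G_1,b)/K_{1,p}$. Choose the lift through a preimage of $z$. It is then compatible with all prime-to-$p$ levels, because it is so at $u$. This gives an equivariant map
$$j':\mathbb P_1|_{U_0}\to M_\infty(G_1,b),\qquad\Theta j'=\theta.$$
The maps $j$ and $j'$ differ by an isomorphism $\mathcal E_b\cong\mathcal E_{b_1}$ over $U_0$.

We claim that this isomorphism comes from an isomorphism of isocrystals (compare [PR1, §4.2]). By the Tannakian formalism and Dieudonné–Manin, it suffices to compute the sections of $\mathcal O(\lambda)$ over $U_0$.

- For $\lambda<0$ there are no nonzero sections, and for $\lambda=0$ they form $\mathbb Q_p$.
- For $\lambda=d/h>0$, the value of a section at a classical point is a Galois-invariant element of $(B^+_{\rm cris})^{\varphi^h=p^d}$. It lies in $\breve{\mathbb Q}_p^{\varphi^h=p^d}=0$. The vanishing locus is closed and classical points are dense, so the section is zero.

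This proves the claim. So we may identify $b$ with $b_1$ in such a way that $j'=j$ over $U_0$.

The maps from $U_L$ to each finite prime-to-$p$ level induced by $\theta$ and by $\Theta j$ now agree on $U_0$. They agree everywhere by the identity theorem. Finally, $\theta$ and $\Theta j$ are two isomorphisms between the same $K_{1,p}$-torsors on a connected space. They agree at a point, so they are equal. ∎

**Proposition 5.3.** *For every lift $P$ over $\mathrm{Spd}\,A$, the cover $Y_{P,C}\to U_C$ is split.*

*Proof.* We construct a section through a given point $(y,\alpha)\in Y_P(C)$ above $u\in U(C)$.

Let $\mathbb P$ be the $\mathcal H(\mathbb Z_p)$-torsor of $P$ on $U$, and let $\mathbb P[1/p]$ be the induced $H(\mathbb Q_p)$-torsor. Choose $\hat y=[h,g]\in\mathrm{Sh}(G)(C)$ above $y$. Through $\alpha$, it defines a point $e\in\mathbb P(C)$.

By axiom 2, $\mathrm{Spec}\,A\to\mathscr S'$ lifts to infinite prime-to-$p$ level. Choose the lift sending $u$ to the image of $\hat y$. It gives an $H(\mathbb Q_p)$-equivariant map
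$$\theta:\mathbb P[1/p]\to\mathrm{Sh}(G^{\rm ad}),\qquad\theta(e)=\hat y^{\rm ad}.$$

**Step 1: enlarging the group.** We use Piatetski-Shapiro's construction. Choose a totally real field $F$ such that $F_p=F\otimes\mathbb Q_p$ is a field splitting $G^{\rm ad}$. Let $\tilde G$ be the simply connected cover of $G^{\rm ad}$, and put
$$G_1=\mathrm{Res}_{F/\mathbb Q}G^{\rm ad}_F,\qquad\tilde G_1=\mathrm{Res}_{F/\mathbb Q}\tilde G_F.$$
The diagonal map defines a Shimura datum $(G_1,X_1)$. It is of abelian type by Deligne's classification [De, §2.3]. Theorem B applies to $G_{1,\mathbb Q_p}$.

**Step 2: local torsors.** By Lemma 5.1, $\mathbb P[1/p]$ is the pullback of $M_\infty(H,b)$ along a map $U\to\mathcal F^a$.

Choose a $z$-extension $H^z\to H$. Lift the local Shimura datum to $H^z$, and lift the image of $e$ to $M_\infty(H^z)(C)$. Let $\tilde M$ be the fibre through this point of
$$M_\infty(H^z)_C\to M_\infty(H^{z,\rm ab})_C.$$
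It is a $\tilde G(\mathbb Q_p)$-torsor over $\mathcal F^a_C$.

The same construction for $\mathrm{Res}_{F_p/\mathbb Q_p}H^z_{F_p}$ gives a $\tilde G_1(\mathbb Q_p)$-torsor $\tilde M_1$ over the admissible locus $\mathcal F^a_{1,C}$ of $G_1$. It comes with an equivariant map $\tilde M\to\tilde M_1$.

Put $\tilde U=U_C\times_{\mathcal F^a_C}\tilde M$. It maps equivariantly to $\mathbb P[1/p]_C$ and has a base point $\tilde e$ above $e$. Apply Lemma 5.2 to the pushout of $\mathbb P$ to a compact open subgroup of $G_1(\mathbb Q_p)$. We obtain a commutative equivariant square
$$\begin{array}{ccc}\tilde U&\longrightarrow&\tilde M_1\\ {\scriptstyle\theta}\downarrow&&\downarrow{\scriptstyle\Theta}\\ \mathrm{Sh}(G^{\rm ad})_C&\longrightarrow&\mathrm{Sh}(G_1)_C.\end{array}$$
The simply connected groups act trivially on the sets of components of these Shimura varieties. Since $U_C$ and $\mathcal F^a_{1,C}$ are connected, $\theta$ and $\Theta$ land in single components $S$ and $S_1$.

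**Step 3: lifting $\theta$.** Let $X^+$ be the component of $X$ containing $h$. Consider the connected Shimura variety
$$\tilde S=\tilde G(\mathbb Q)\backslash X^+\times\tilde G(\mathbb A_f).$$
Map it to $\mathrm{Sh}(G)_C$ by $[h',a]\mapsto[h',ag]$. This map is equivariant if $\gamma\in\tilde G(\mathbb Q_p)$ acts on $\tilde S$ by right translation by $g_p\gamma g_p^{-1}$.

The induced map $\tilde S\to S$ is a torsor under a profinite group $\Delta$ [De, §2.1]. This group is the kernel of the map between the completions of $G^{\rm ad}(\mathbb Q)^+$ for the congruence topologies of $\tilde G$ and of $G^{\rm ad}$. It commutes with $\tilde G(\mathbb A_f)$, because its image in $G^{\rm ad}(\mathbb A_f)$ is trivial.

Define $\tilde S_1\to S_1$ and $\Delta_1$ in the same way. The map $\tilde S\to\tilde S_1$ is injective, since $\tilde G_1(\mathbb Q)\cap\tilde G(\mathbb A_f)=\tilde G(\mathbb Q)$. Hence $\Delta\to\Delta_1$ is injective.

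By descent we obtain a $\Delta$-torsor and a $\Delta_1$-torsor
$$(\tilde U\times_S\tilde S)/\tilde G(\mathbb Q_p)\to U_C,\qquad(\tilde M_1\times_{S_1}\tilde S_1)/\tilde G_1(\mathbb Q_p)\to\mathcal F^a_{1,C}.$$
The pushout of the first to $\Delta_1$ is the pullback of the second. The second is trivial by Theorem B. Since $\Delta\to\Delta_1$ is injective, the monodromy of the first is trivial too.

Take its section through $(\tilde e,[h,1])$. This gives a $\tilde G(\mathbb Q_p)$-equivariant lift of $\theta$,
$$\tilde\theta:\tilde U\to\tilde S\to\mathrm{Sh}(G)_C,\qquad\tilde\theta(\tilde e)=\hat y.$$

**Step 4: the section.** Let $\tilde K\subset\tilde G(\mathbb Q_p)$ be the stabilizer of $\mathbf x$. It is the preimage of both $K_p$ and $\mathcal H(\mathbb Z_p)$.

Let $\tilde U_0\subset\tilde U$ be the preimage of $\mathbb P_C$. The relative position of $\tilde U$ and $\mathbb P_C$ is a locally constant function
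$$U_C\to\tilde G(\mathbb Q_p)\backslash H(\mathbb Q_p)/\mathcal H(\mathbb Z_p).$$
It is trivial at $u$, hence everywhere. So $\tilde U_0$ is a $\tilde K$-torsor over $U_C$.

Thus $\tilde\theta$ descends to a map $s:U_C\to\mathrm{Sh}_{K,C}$, and it gives an isomorphism
$$s^*\mathbb P_K\cong\tilde U_0\times^{\tilde K}\mathcal H(\mathbb Z_p)=\mathbb P_C.$$

The map $s$ lifts the inclusion of $U_C$ in $\mathscr S'_C$. On the factor $G^{\rm ad}$ this holds by construction. On the zero-dimensional factor $G^{\rm ab}$ it holds by connectedness.

The displayed isomorphism equals $\alpha$ at $u$. So it lifts the given isomorphism of $\mathcal H'(\mathbb Z_p)$-torsors at $u$, and hence everywhere. This is the required section. ∎

## 6. Descent to $\breve E$ and proof of Theorem A

Call $x\in\mathscr S'(k)$ *unramified* if $Y_P\to U$ is split over $\breve E$ for every lift $P$ on the completion at $x$. We show that every point is unramified.

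**Lemma 6.1.** *The unramified points form an open and closed subset of $\mathscr S'(k)$.*

*Proof.* The question is étale local. By Proposition 4.4, we may work on an affine formal scheme $V$, étale over the completion of $\mathscr S'_{\mathcal O_{\breve E}}$, which carries a lift $P$.

By Lemmas 4.2 and 4.3(b), each lift on the completion at a closed point is isomorphic to one of finitely many twists $tP$. The covers $Y_{tP}$ are defined on all of $V_\eta$. Let $Y$ be their disjoint union. A point is unramified if and only if $Y$ splits on its tube.

Fix $x\in V(k)$. By Proposition 5.3, $Y$ splits on the tube of $x$ over a finite Galois extension $L/\breve E$. Let $V_L$ be the normalization of $V\otimes\mathcal O_L$, and let $\mathcal Y$ be its normalization in $Y_L$. Tubes are geometrically connected, so $V_L(k)=V(k)$ by (Q7). Also by (Q7), $\mathcal Y\to V_L$ is finite étale after shrinking $V$ around $x$.

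The group $\mathrm{Gal}(L/\breve E)$ fixes every $k$-point of $V_L$, so it acts trivially on the reduced special fibre. It therefore acts on $\mathcal Y_{\rm red}$ by automorphisms of a finite étale cover of $(V_L)_{\rm red}$.

The fibre of this cover over a point $x'$ is the set of geometric components of $Y$ over the tube of $x'$. So $x'$ is unramified if and only if the action on this fibre is trivial. That condition is open and closed. ∎

**Lemma 6.2.** *Every connected component of $\mathscr S'_{\mathcal O_{\breve E}}$ contains an unramified point.*

*Proof.* **Choice of a special point.** Choose a geometric component of the generic fibre of the given component. Through $\iota_0$, it is the image of $X'^+\times\{g'\}$ for some $g'\in G'(\mathbb A_f)$. Let $N\supset\mathbf E$ be a Galois number field which splits $G'$ and over which all geometric components at level $K'$ are defined.

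The variety of maximal tori of $G'$ is rational, so it satisfies weak approximation. Hence there is a maximal $\mathbb Q$-torus $T'\subset G'$ with the following properties.

- Some $h'\in X'^+$ factors through $T'_{\mathbb R}$.
- The torus $g_p'^{-1}T'_{\mathbb Q_p}g'_p$ is adapted. This can be imposed because $K'_p$-conjugates of adapted tori are adapted.
- Each conjugacy class of the Weyl group is the Frobenius class of $T'$ at some auxiliary prime that splits completely in $N$.

The last condition is the usual construction of generic tori [PrR]. A proper subgroup of a finite group misses some conjugacy class. So $\mathrm{Gal}(\overline{\mathbb Q}/N)$ acts on $X_*(T')$ through the full Weyl group.

An adapted torus lies in a Borel subgroup defined over $\breve{\mathbb Q}_p$. Under $\iota_0$, the Weyl conjugate $w\mu_{h'}$ that is dominant for this Borel is defined over $\breve E$. Choose $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/N)$ acting as $w$, and put $\iota=\iota_0\sigma$. Then $\iota$ maps the reflex field of $(T',h')$ into $\breve E$. The point $y'=\iota([h',g'])$ lies in the chosen component, because $\sigma$ fixes $N$.

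This point comes from the Shimura variety of $(T',h')$ at parahoric level. By the toral case of (Q1), it is $\breve E$-rational at every prime-to-$p$ level. By axiom 1, it extends to $\mathscr S'(\mathcal O_{\breve E})$. Let $x$ be its reduction.

**The point $x$ is unramified.** Let $y=\iota([h,g])$ be any geometric point of $\mathrm{Sh}_K$ above $y'$. Then $f(h)=\gamma h'$ and $f(g)=\gamma g'k'$ for some $\gamma\in G'(\mathbb Q)$ and $k'\in K'$. Put $T=f^{-1}(\gamma T'\gamma^{-1})$. Then $h$ factors through $T_{\mathbb R}$, the torus $g_p^{-1}T_{\mathbb Q_p}g_p$ is adapted, and $(T,h)$ has the same reflex field as $(T',h')$.

By the toral case of (Q1) again, $y$ is $\breve E$-rational. Pushing out the toral shtuka extends $y^*P_{K,E}$ to a shtuka $Q$ over $\mathcal O_{\breve E}$. By (Q2), $Q$ is a lift of $y'^*P'$.

Now let $P$ be any lift on the completion at $x$. By Lemmas 4.2 and 4.3(b), $\mathrm{Isom}(Q,y'^*P)$ is split. So the whole fibre of $Y_P$ over $y'$ consists of $\breve E$-points. By Proposition 5.3, this fibre is Galois-equivariantly identified with $\pi_0(Y_{P,C})$. Hence $Y_P$ is split. ∎

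*Proof of Theorem A.* By Lemmas 6.1 and 6.2 and the connectedness statement in (Q1), every point of $\mathscr S'(k)$ is unramified.

Define $\mathscr S_K$ to be the normalization of $\mathscr S'$ in $\mathrm{Sh}_K$. It is normal, flat over $\mathcal O_E$ and finite over $\mathscr S'$. It does not depend on $K'^p$.

**Étaleness.** Let $U$ be the tube of $x\in\mathscr S'(k)$, and let $U_1$ be a connected component of its preimage in $\mathrm{Sh}_K$. Choose a lift $P$ at $x$ and a point $y\in U_1(C)$.

By Lemma 4.2, $y$ lifts to $Y_{tP}$ for some $t$. Since $Y_{tP}$ is split, $U_1\to U$ has a section, and so it is an isomorphism. By (Q7), $\mathscr S_K\to\mathscr S'$ is étale.

**Axioms 1 and 2.** Axiom 1 follows from axiom 1 for $\mathscr S'$ and the valuative criterion for finite maps. The Hecke maps extend by functoriality of normalization. They are finite étale because source and target are finite étale over a common model for $G'$.

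**Axiom 3.** Let $z\in\mathscr S_K(k)$, with tube $U_1\cong U$. By Proposition 4.4, there is an affine étale neighbourhood $V$ of $z$ whose $p$-adic completion $\hat V$ carries a lift $P$ of $P'$.

After twisting $P$, the cover $I=\mathrm{Isom}(P_{K,E},P)$ of $\hat V_\eta$ is nonempty over $U_1$. There it is an open and closed part of $Y_P$, so it has a section. By (Q7), the normalization of $\hat V$ in $I$ is étale at some point above $z$.

After refining $V$, the cover $I$ therefore has a section on all of $\hat V_\eta$. This section glues $P$ and $P_{K,E}$ to a shtuka on $V$. By the full faithfulness in (Q2), these local extensions carry a unique descent datum. They descend to a shtuka $P_K$ on $\mathscr S_K$, which is a lift of $P'$.

**Axiom 4.** The complete local rings of $\mathscr S_K$ and $\mathscr S'$ at corresponding $k$-points agree. Apply Lemma 5.1 to the restriction of $P_K$. ∎

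*Proof of the Corollary.* Here $\mathscr S'$ is the smooth model of Kisin [Ki] and Kim–Madapusi Pera [KM]; see [IKY, MY]. So its finite étale cover $\mathscr S_K$ is smooth.

Let $V$ be a regular formally smooth $\mathcal O_E$-scheme, with a map $V_E\to\varprojlim\mathrm{Sh}_K$. The induced map for $G'$ extends to $V$, by the extension property of those models. Since $V$ is normal, the extension lifts uniquely to the normalizations $\mathscr S_K$. ∎

## References

- [An] J. Anschütz, *Extending torsors on the punctured Spec($A_{\inf}$)*, J. reine angew. Math. 783 (2022).
- [AGLR] J. Anschütz, I. Gleason, J. Lourenço, T. Richarz, *On the $p$-adic theory of local models*, arXiv:2201.01234.
- [BST] B. Bakker, A. Shankar, J. Tsimerman, *Integral canonical models of exceptional Shimura varieties*, arXiv:2405.12392.
- [Be] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).
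- [Da] P. Daniels, *Canonical integral models for Shimura varieties of toral type*, arXiv:2207.09513.
- [DHKZ1] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *On a conjecture of Pappas and Rapoport*, 2024.
- [DHKZ2] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *Igusa stacks and the cohomology of Shimura varieties*, 2024.
- [DY] P. Daniels, A. Youcis, *Canonical integral models of Shimura varieties of abelian type*, arXiv:2402.05727.
- [dJ] A. J. de Jong, *Crystalline Dieudonné module theory via formal and rigid geometry*, Publ. Math. IHÉS 82 (1995).
- [De] P. Deligne, *Variétés de Shimura*, Proc. Sympos. Pure Math. 33, part 2 (1979).
- [Fa] L. Fargues, *$G$-torseurs en théorie de Hodge $p$-adique*, Compos. Math. 156 (2020).
- [Gl] I. Gleason, *On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties*, arXiv:2107.03579.
- [GLX] I. Gleason, D. G. Lim, Y. Xu, *The connected components of affine Deligne–Lusztig varieties*, 2022.
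- [GL1] I. Gleason, J. Lourenço, *Tubular neighborhoods of local models*, Duke Math. J. 173 (2024).
- [GL2] I. Gleason, J. Lourenço, *On the connectedness of $p$-adic period domains*, 2022.
- [Gü] A. Güthge, *Perfect-prismatic $F$-crystals and $p$-adic shtukas in families*, 2023.
- [IKY] N. Imai, H. Kato, A. Youcis, *The prismatic realization functor for Shimura varieties of abelian type*, 2023.
- [KP] T. Kaletha, G. Prasad, *Bruhat–Tits theory: a new approach*, Cambridge Univ. Press, 2023.
- [KM] W. Kim, K. Madapusi Pera, *2-adic integral canonical models*, Forum Math. Sigma 4 (2016).
- [Ki] M. Kisin, *Integral models for Shimura varieties of abelian type*, J. Amer. Math. Soc. 23 (2010).
- [LS] K.-W. Lan, B. Stroh, *Nearby cycles of automorphic étale sheaves*, Compos. Math. 154 (2018).
- [Lü] W. Lütkebohmert, *Riemann's existence problem for a $p$-adic field*, Invent. Math. 111 (1993).
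- [MY] K. Madapusi, A. Youcis, *On canonicity for integral models of Shimura varieties with hyperspecial level*, arXiv:2604.06442.
- [MW] S. Mao, P. Wu, *Canonical extensions of $p$-adic shtukas on toroidal compactifications of Shimura varieties*, arXiv:2605.30086.
- [PR1] G. Pappas, M. Rapoport, *$p$-adic shtukas and the theory of global and local Shimura varieties*, Camb. J. Math. 12 (2024).
- [PR2] G. Pappas, M. Rapoport, *On integral local Shimura varieties*, arXiv:2204.02829.
- [PrR] G. Prasad, A. Rapinchuk, *Irreducible tori in semisimple groups*, Int. Math. Res. Not. (2001).
- [SW] P. Scholze, J. Weinstein, *Berkeley lectures on $p$-adic geometry*, Princeton Univ. Press, 2020.
- [Ta] Y. Takaya, *Relative representability and parahoric level structures*, arXiv:2402.07135.
- [Va] A. Vasiu, *Integral canonical models of Shimura varieties of preabelian type*, arXiv:math/0307098.
- [Wu] P. Wu, *Arithmetic compactifications of integral models of Shimura varieties of abelian type*, 2025.
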